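# Compact Bonnet pairs exist in every positive genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge2$ we construct two smooth closed immersed surfaces of genus $g$ in $\mathbb R^3$ that have the same metric and the same mean curvature function, but whose images are not congruent. Previously only tori were known. The construction also shows that the Polymerakis–Vlachos bound of three Bonnet mates in $\mathbb R^4$ is attained in every genus $g\ge 2$.

## 1. Introduction

A *Bonnet pair* consists of two noncongruent immersions of a connected oriented surface into $\mathbb R^3$ with the same metric and the same mean curvature function. The global Bonnet problem asks which closed surfaces carry such a pair. The best previous results are the following.

- Lawson and Tribuzy [LT] proved that there is no pair of genus $0$. They also proved that a closed surface of nonconstant mean curvature has at most one mate. Further nonexistence criteria are in [JMN].
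- Polymerakis and Vlachos [PV, Theorem 1] proved that a closed oriented surface in $\mathbb R^4$ has at most three mates if neither component of its Gauss map is harmonic. Here a *mate* is another congruence class of isometric immersions, related to the given one by a parallel isometry of normal bundles that preserves the mean curvature vector. Simply connected surfaces with three mates appear in [P].
- Bobenko, Hoffmann and Sageman-Furnas [BHS] found the first compact Bonnet pairs. They are real analytic tori, built from elliptic functions.

The case $g\ge2$ has remained open; see [S, Remark 18] for a recent statement. We settle it.

**Theorem A.** *Let $M$ be a closed oriented surface of genus $g\ge2$. There are $C^\infty$ immersions $F_+,F_-:M\to\mathbb R^3$ with the same metric and the same mean curvature function such that no isometry of $\mathbb R^3$ maps the set $F_+(M)$ onto $F_-(M)$. Neither immersion factors through a nontrivial covering.*

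With [LT] and [BHS], this shows that **a closed orientable surface carries a smooth Bonnet pair if and only if it is not a sphere.**

**Theorem B.** *For every $g\ge2$ there is a closed oriented immersed surface of genus $g$ in $\mathbb R^4$ that satisfies the hypothesis of [PV, Theorem 1] and has exactly three mates.*

Self-intersections cannot be avoided in Theorem A. This is a short consequence of a known form of the positive mass theorem, but I have not seen it recorded.

**Proposition C.** *No compact Bonnet pair in $\mathbb R^3$ consists of two embeddings.*

Our examples contain open minimal pieces. They are therefore not real analytic, and their mean curvature is not constant. We make no claim about those two classes.

**Method.** As in [BHS], we use the formula of Kamberov, Pedit and Pinkall [KPP], which turns an isothermic surface into a Bonnet pair when certain periods vanish. Our isothermic surface is a thin pillow: two nearly planar sheets joined along narrow folds. It is assembled by reflections, in the manner of Lawson [L], from an L-shaped piece.

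The Gauss–Codazzi system on this piece couples an elliptic equation to a hyperbolic one. The L-shape ensures that no characteristic in the piece joins two folds, which leaves enough freedom to kill the periods. For the planar periods we first solve along an arc and then approximate holomorphically, an idea familiar from [AF].

## 2. Isothermic surfaces

Identify $\mathbb R^3$ with the imaginary quaternions, with basis $\mathbf i,\mathbf j,\mathbf k$, and call $\mathbf k$ vertical. For $X,X'\in\mathbb R^3$,
$$XX'=-X\cdot X'+X\times X',\qquad XX'X=|X|^2X'-2(X\cdot X')X.$$
Let $w=x+iy$. The Gauss–Codazzi equations in conformal curvature line coordinates are
$$a_y=bu_y,\qquad b_x=au_x,\qquad \Delta u+ab=0. \tag{1}$$
Put $\varpi=u_x\,dy-u_y\,dx$. Then (1) is the integrability condition for a positive orthonormal frame satisfying
$$de_1=\varpi e_2+an\,dx,\qquad de_2=-\varpi e_1+bn\,dy,\qquad dn=-ae_1dx-be_2dy. \tag{2}$$
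Define $\Xi=(Y,f,V,W)$, with values in $\mathbb R^3\oplus\mathbb R^3\oplus\mathbb H\oplus\mathbb R^3$, by
$$dY=e^u(e_1dx+e_2dy),\quad df=e^{-u}(e_1dx-e_2dy),\quad dV=f\,dY,\quad dW=f\,dY f. \tag{3}$$
The first two forms are closed by (2). The last two are closed because $df\wedge dY=dY\wedge df=0$.

Let $R\in O(3)$ act as usual on $Y,f,W$, by $(\det R)R$ on $\operatorname{Im}V$, and trivially on $\operatorname{Re}V$. This action preserves the last two equations in (3).

### 2.1 The associated Bonnet surfaces

Let $c,c'\in\mathbb H$ have nonzero real parts $c_0,c_0'$. Put $\lambda=c+f$, $\lambda'=c'+f$ and
$$F=F_{c,c'}=\bar cYc'+\bar c\bar V-Vc'-W,\qquad\text{so that}\qquad dF=\bar\lambda\,dY\lambda'. \tag{4}$$
For $c'=c$ this is the formula of [KPP]. Since $\lambda,\lambda'$ never vanish, $F$ is an immersion into $\mathbb H=\mathbb R^4$ with metric $|\lambda\lambda'|^2|dY|^2$. An orthonormal normal frame is
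$$N=\bar\lambda n\lambda'/|\lambda\lambda'|,\qquad N_0=\bar\lambda\lambda'/|\lambda\lambda'|.$$
Differentiating (4) gives
$$F_{xx}=\bar\lambda Y_{xx}\lambda'+\lambda'-\bar\lambda,\quad F_{yy}=\bar\lambda Y_{yy}\lambda'-\lambda'+\bar\lambda,\quad F_{xy}=\bar\lambda Y_{xy}\lambda'-n\lambda'-\bar\lambda n.$$
Hence the mean curvature vector and the normal connection are
$$\vec H=\frac{(a+b)e^{-u}}{2|\lambda\lambda'|}N,\qquad dN_0\cdot N=\frac{df\cdot(n\lambda')}{|\lambda'|^2}-\frac{df\cdot(\bar\lambda n)}{|\lambda|^2}, \tag{5}$$
and
$$F_{xy}\cdot N=-\frac{c_0|\lambda'|^2+c_0'|\lambda|^2}{|\lambda\lambda'|}. \tag{6}$$
Write $c^*=-\bar c$. Since $df\cdot n=0$, **the metric, the coefficient of $\vec H$ and the connection form are unchanged when $c$ is replaced by $c^*$, or $c'$ by $c'^*$.**

The map $F_c:=F_{c,c}$ takes values in $\mathbb R^3$. Its second fundamental form is
$$\mathrm{II}=|\lambda|^2e^u(a\,dx^2+b\,dy^2)+2(\lambda\cdot n)(dx^2-dy^2)-4c_0\,dx\,dy. \tag{7}$$
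Our pair will be $F_c,F_{c^*}$. The task is to make $\Xi$ single-valued on a closed surface, with $Y$ an immersion.

### 2.2 Planar solutions

Suppose $a=b=0$, $n=\mathbf k$, and $f$ is horizontal. Identify $X_1\mathbf i+X_2\mathbf j$ with $X_1+iX_2$. Then $u=\operatorname{Re}h$ and $e_1=e^{i\operatorname{Im}h}$ for a holomorphic function $h$. With $G=\bar f$ (complex conjugate),
$$dY=e^hdw,\quad dG=e^{-h}dw,\quad dV\cdot\mathbf k=\operatorname{Im}(G\,dY),\quad dW=-\overline{G^2dY}. \tag{8}$$

### 2.3 A period functional

Let $dX,dG$ be integrable complex 1-forms on a compact interval, with $G=0$ at the initial point. Put
$$\mathcal P(dX,dG)=\Big(\int dX,\ \int dG,\ \int G\,dX,\ \int G^2dX\Big).$$
This is a continuous polynomial map on $L^1\times L^1$. Let $X$ and $Q$ be the primitives of $dX$ and $G\,dX$ that vanish at the final point. For bounded $\ell$, integration by parts gives
$$\frac d{ds}\Big|_{0}\mathcal P(e^{s\ell}dX,e^{-s\ell}dG)=\Big(\int\ell\sigma_j\Big)_{j=1}^4, \tag{9}$$
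where
$$\sigma_1=dX,\quad\sigma_2=-dG,\quad\sigma_3=d(XG),\quad\sigma_4=G^2dX+2Q\,dG.$$

**Lemma 1.** *Suppose that, on one side of a point $t_0$, the derivatives $X'$ and $G'$ are asymptotic to nonzero multiples of $|t-t_0|^{-1/3}$ and $|t-t_0|^{1/3}$. Then the $\sigma_j$ are linearly independent over $\mathbb C$ on that side.*

*Proof.* Their span is unchanged by adding constants to $X$ or $Q$. It is also unchanged by $(G,Q)\mapsto(G+C,Q+CX)$. So we may assume that $X,G,Q$ vanish at $t_0$. With $s=|t-t_0|$ we have $X\sim As^{2/3}$, $G\sim Bs^{4/3}$ and $Q\sim ABs^2/3$, where $AB\neq0$. The four forms then have exact orders $-\frac13,\frac13,1,\frac73$ in $s$. ∎

## 3. Closing conditions

Fix $g\ge2$ and put
$$\gamma=\frac{\pi}{2g-2},\qquad\tau=\cos\gamma\,\mathbf i+\sin\gamma\,\mathbf j,\qquad\nu=-\sin\gamma\,\mathbf i+\cos\gamma\,\mathbf j.$$
For $\delta\ge0$ let
$$P_\delta=([0,3+\delta]\times[0,1])\cup([0,1]\times[0,3+\delta]),\qquad P=P_0.$$
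At the reflex corner $Z=1+i$ we use the coordinate $z=(w-Z)^{2/3}$, in which $Z$ is an ordinary boundary point. Then $P_\delta$ is a right-angled pentagon. We assign to each edge a reflection, writing $R_m$ for the reflection in $m^\perp$.

| Edge | Location | Reflection |
|---|---|---|
| $S_1$ | $y=0$ | $R_{\mathbf j}$ |
| $T_2$ | $x=3+\delta$ | $R_{\mathbf k}$ |
| $S_3$ | the two segments meeting at $Z$ | $R_\nu$ |
| $T_1$ | $y=3+\delta$ | $R_{\mathbf k}$ |
| $S_2$ | $x=0$ | $R_{\mathbf i}$ |

These reflections generate a group $\Gamma$ of order $8(g-1)$. It is the product of $\{1,R_{\mathbf k}\}$ and a dihedral group of order $4(g-1)$.

Form $M$ from $\Gamma\times P_\delta$ by identifying $(R,w)$ with $(RR_m,w)$ when $w$ lies on an edge labelled $R_m$. Adjacent edges carry distinct commuting reflections, so four tiles meet at each right-angled corner. Thus $M$ is a closed connected surface, oriented by $\det R$, and
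$$\chi(M)=8(g-1)\big(1-\tfrac52+\tfrac54\big)=2-2g.$$

Parametrize $S_3$ by $|t|\le2+\delta$, with $w=Z-t$ for $t\le0$ and $w=Z+it$ for $t\ge0$. Its initial point is $B=S_3\cap T_2$. Let $\Theta(t)$ be smooth, with $\Theta(0)=0$ and $\Theta(\pm(2+\delta))=\pm\pi/2$. Call a real solution of (1) on $P_\delta\setminus\{Z\}$ *admissible* if:

1. the even reflections of $u,a,b$ in the edges are smooth;
2. near $Z$, $a=b=0$ and $u+\frac13\log|w-Z|$ is bounded;
3. along $S_3$, $a=\Theta'$ for $t<0$ and $b=\Theta'$ for $t>0$.

The bounded function in condition 2 is harmonic with zero Neumann data, hence smooth in $z$. By (8), applied in the tangent plane at $Z$, the maps $Y$ and $f$ are smooth in $z$ and $Y$ is an immersion at $Z$. By (3), all of $\Xi$ is smooth there.

By (2), the unit conormal of $Y$ is constant along each edge. Let $m$ be the outer conormal along $S_3$. The unit tangent $\mathbf t$ of $S_3$ is $-e_1$ for $t<0$ and $e_2$ for $t>0$. Therefore
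$$\mathbf t=\cos\Theta\,\mathbf t(0)+\sin\Theta\,n(Z),\qquad dY=e^u\mathbf t\,dt,\qquad df=-\operatorname{sgn}(t)e^{-u}\mathbf t\,dt. \tag{10}$$
The diagonal from $0$ to $Z$ meets $S_3$ orthogonally in the coordinate $z$. Along it,
$$(e_1+e_2)/\sqrt2\to m,\qquad(e_2-e_1)/\sqrt2\to\mathbf t(0). \tag{11}$$

We normalize by
$$(e_1,e_2,n)(0)=(\mathbf i,\mathbf j,\mathbf k),\quad Y(0)=V(0)=W(0)=0,\quad f(0)\in\mathbb R\mathbf k,\quad f(B)\cdot\mathbf k=0, \tag{12}$$
and define nine periods:
$$\Pi'=\big(m\cdot\tau,\ Y(Z)\cdot\nu,\ f(Z)\cdot\nu,\ V(Z)\cdot\mathbf k,\ W(Z)\cdot\nu\big),$$
$$\Pi''=\operatorname{Im}\mathcal P\big(e^{u+i\Theta}dt,\ -\operatorname{sgn}(t)e^{-u-i\Theta}dt\big)\quad\text{along }S_3.$$

**Proposition 2.** *Suppose an admissible solution has $\Pi'=0$ and $\Pi''=0$. After vertical translations of $Y$ and $W$, the formula $\Xi(R,w)=R\,\Xi(w)$ defines a smooth map on $M$, and $Y:M\to\mathbb R^3$ is an immersion.*

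*Proof.* We repeatedly use the following consequence of (3). Along an edge with conormal $m'$, both $Y\cdot m'$ and $f\cdot m'$ are constant. If moreover $f\cdot m'=0$, then $W\cdot m'$ is constant and $\operatorname{Im}V$ changes only in the direction $m'$. In particular, $\Xi$ is fixed by $R_{\mathbf j}$ on $S_1$ and by $R_{\mathbf i}$ on $S_2$.

The conormals of $T_1,T_2$ are, up to sign, the tangents of $S_3$ at its ends. By (10) both are $\pm n(Z)$. They are orthogonal to $\mathbf i$ and $\mathbf j$ respectively, so $n(Z)=\pm\mathbf k$. Now $\Pi'=0$ gives $m=\pm\nu$, and $Y,f,W\perp\nu$ along $S_3$.

On $S_3$ put $X=Y\cdot\mathbf t(0)+iY\cdot n(Z)$ and $G=f\cdot\mathbf t(0)-if\cdot n(Z)$. By (10), $dX$ and $dG$ are the forms in $\Pi''$. By (12), $G(B)$ is real, and adding a real constant to $G$ preserves the vanishing of the four imaginary parts in $\Pi''$. Up to sign, the imaginary parts of $dX,\ dG,\ G\,dX,\ G^2dX$ are
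$$dY\cdot\mathbf k,\qquad df\cdot\mathbf k,\qquad dV\cdot\nu,\qquad dW\cdot\mathbf k.$$
Hence $Y\cdot\mathbf k$, $f\cdot\mathbf k$, $W\cdot\mathbf k$ and $\operatorname{Im}V$ take equal values at the two ends of $S_3$. Thus $f$ is horizontal on $T_1\cup T_2$. After vertical translations, so are $Y$ and $W$.

The horizontal part of $\operatorname{Im}V$ is the same constant on $T_1$ and $T_2$. It is parallel to $\mathbf i$ at $T_1\cap S_2$ and to $\mathbf j$ at $T_2\cap S_1$, so it is zero. Finally, $V(Z)\cdot\mathbf k=0$ gives $\operatorname{Im}V\in\mathbb R\nu$ along $S_3$.

So on every edge $\Xi$ is fixed by the assigned reflection. The reflected map solves (2) and (3) with the evenly reflected coefficients and the same values on the edge. It is therefore the smooth continuation of $\Xi$. At $Z$ this is Schwarz reflection in $z$. ∎

## 4. The equations on $P$

In the fixed point arguments we allow complex-valued functions and extend all products bilinearly. Every map we construct sends real data to real solutions.

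Let $\mathcal A$ be the Banach algebra of series $v=\sum_{k\ge0}v_k\cos\pi kx$ on $[0,1]$ with $\sum|v_k|<\infty$. Let $D$ be the Fourier multiplier $\pi k$, and let $\mathcal A^1=\{v\in\mathcal A:Dv\in\mathcal A\}$. We have $\sum(1+k^2)|v_k|^2\le C\|v\|_{C^1}^2$, so Cauchy–Schwarz gives:

> **(∗)** The inclusion $C^1[0,1]\subset\mathcal A$ is compact. Uniformly bounded multipliers that tend to zero for each $k$ tend to zero in norm as operators $C^1\to\mathcal A$.

Let $\mathcal U$ be the affine Banach space $-\frac13\log|w-Z|+C^1(P)$, using the coordinate $z$ near $Z$. For $0<\rho<1$ put $P^\rho=P\cap[1-\rho,2]^2$. In Sections 4–7, $T_1$ and $T_2$ denote the edges of $P$, each identified with $[0,1]$.

**Lemma 3.** *Fix $\rho$. Let $v\in(\mathcal A^1)^2$, and let $\varphi\in C^1(P)$ vanish on $P^\rho$. There is a unique $u\in\mathcal U$ with $\Delta u=\varphi$, with zero Neumann data on $(S_1\cup S_2\cup S_3)\setminus\{Z\}$, and with $u=v_j$ on $T_j$. Its outer normal derivative on $T_j$ is $Dv_j+K_j$, where $K_j\in C^1[0,1]$. Both $u$ and $K_j$ are continuous affine functions of $(v,\varphi)$.*

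*Proof.* Subtract a radial cutoff of $-\frac13\log|w-Z|$. Near $T_1$, subtract $\sum_k v_{1,k}e^{-\pi k(3-y)}\cos\pi kx$, cut off in $y$. This function is $C^1$, has smooth Laplacian, and has normal derivative $Dv_1$. Do the same near $T_2$.

What remains is a mixed problem with zero boundary data and a Lipschitz source vanishing near $Z$. It has a unique $H^1$ solution. Reflect it evenly in the edges $S_j$, using $z$ near $Z$. Schauder estimates then bound it in $C^{2,1/2}$ up to the edges $T_j$. ∎

**Lemma 4.** *Let $\mathcal R$ be a closed coordinate rectangle containing $(x_0,y_0)$, and let $r\ge1$. Given $u\in C^r(\mathcal R)$ and $C^r$ data $a(\cdot,y_0)$, $b(x_0,\cdot)$, the system $a_y=bu_y$, $b_x=au_x$ has a unique continuous solution. It lies in $C^r(\mathcal R)$, depends holomorphically on the inputs, and is bounded on bounded sets of inputs.*

*Proof.* A system $a_y=\varphi_1b$, $b_x=\varphi_2a$ with coefficients and data in $C^k$ is uniquely solved in $C^k$ by a Neumann series. Indeed, its integral operator has norm $O(1/L)$ for the norm
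$$\sum_{|I|\le k}L^{-|I|}\sup e^{-L(|x-x_0|+|y-y_0|)}|\partial^I\cdot|.$$
This proves the assertions with $C^{r-1}$ in place of $C^r$ for the solution.

For smooth inputs, $\hat a=a_x-bu_x$ and $\hat b=b_y-au_y$ satisfy
$$\hat a_y=-u_x\hat b,\qquad\hat b_x=-u_y\hat a.$$
The coefficients and data of this system are again controlled in $C^{r-1}$. By approximation, $a_x=\hat a+bu_x$ and $b_y=\hat b+au_y$ hold for $C^r$ inputs. This gives the last derivative. ∎

### The free data

Let $J=(-2,-1)\cup(1,2)$. Let $\mathcal T$ be the set of smooth functions $\theta$ on $[-2,2]$ that vanish near $[-1,1]$ and equal $\pm1$ near $\pm2$. It is an affine space over $C_c^\infty(J)$.

Let $\mathcal D$ consist of the restrictions to $[0,1]$ of even functions in $C_c^\infty(-1,1)$. Its closure in $C^1$ is
$$\overline{\mathcal D}=\{\alpha:\alpha'(0)=\alpha'(1)=\alpha(1)=0\}.$$
For $\theta\in\mathcal T$ and $\alpha\in\mathcal D^2$ we prescribe
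$$a(x,2)=\alpha_1(x),\quad b(2,y)=\alpha_2(y),\quad a=\theta'\text{ on }S_3\cap\{t<0\},\quad b=\theta'\text{ on }S_3\cap\{t>0\}. \tag{13}$$

Suppose the $\alpha_j$ vanish on $[1-\rho,1]$, and let $u\in\mathcal U$. Multiply $u$ by a radial cutoff about $Z$ that vanishes near $Z$ and equals $1$ outside $P^\rho$. We solve the first two equations of (1) in two stages.

1. Apply Lemma 4 on $[0,1]\times[1,3]$ and on $[1,3]\times[0,1]$, with the data (13). By uniqueness, the solutions vanish on the parts of these rectangles in $P^\rho$.
2. We now have $C^1$ values of $a$ on the whole segment $y=1$, and of $b$ on the whole segment $x=1$. Apply Lemma 4 with these data on $[0,3]\times[0,1]$ and on $[0,1]\times[0,3]$.

By uniqueness, the solutions agree on overlaps and vanish on $P^\rho$. The cutoff therefore has no effect. We obtain $a,b\in C^1(P)$, holomorphic in the inputs and bounded on bounded sets.

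Lemma 3 and the contraction principle now solve
$$\Delta u=-\varepsilon^2ab,\qquad u|_{T_j}=v_j, \tag{14}$$
with zero Neumann data on the $S_j$, for small $\varepsilon$. This holds uniformly for parameters $\mathbf p=(v,\theta,\alpha)$ in a bounded set with $\rho$ fixed. The solution is holomorphic in $\mathbf p$. The functions $u,a,b,K_j$ differ by $O(\varepsilon^2)$ in $C^1$ from their values at $\varepsilon=0$. The triple $(u,\varepsilon a,\varepsilon b)$ solves (1).

## 5. The limit problem

Take $\varepsilon=0$, so that $u$ is harmonic and depends only on $v$. Define
$$\Psi_0(\mathbf p)=(E_1,E_2,\Pi_0',\Pi_0'')\in\mathcal A^2\times\mathbb R^9$$
as follows. First,
$$E_1=(u_y-a)|_{T_1},\qquad E_2=(u_x-b)|_{T_2}.$$

Next, $\Pi'_0$ is $\Pi'$ for the planar solution $(u,0,0)$ with $\Xi(0)=0$. For real data write $u=\operatorname{Re}h$ with $h(0)$ real. Let $(\mathcal P_j)=\mathcal P(e^hdw,e^{-h}dw)$ along the diagonal, and let $\vartheta$ be the limit of $\operatorname{Im}h$ at $Z$ along it. By (8) and (11),
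$$\Pi_0'=\big(\cos(\vartheta+\tfrac\pi4-\gamma),\ \operatorname{Im}(e^{-i\gamma}\mathcal P_1),\ -\operatorname{Im}(e^{i\gamma}\mathcal P_2),\ \operatorname{Im}\mathcal P_3,\ \operatorname{Im}(e^{i\gamma}\mathcal P_4)\big).$$

Finally, $\Pi_0''=(\int\theta\sigma_j)_{j=1}^4$, where the $\sigma_j$ are formed from $dX=e^udt$ and $dG=-\operatorname{sgn}(t)e^{-u}dt$ on $S_3$.

Computing $E_1,E_2$ requires Lemma 4 only on $[0,1]\times[2,3]$ and $[2,3]\times[0,1]$, away from $Z$. So $\Psi_0$ is defined and analytic for all $\alpha\in(C^1[0,1])^2$.

**Proposition 5.** *There are a real zero $\mathbf p_0\in(\mathcal A^1)^2\times\mathcal T\times\mathcal D^2$ of $\Psi_0$ and finite-dimensional spaces $\mathcal T'\subset C_c^\infty(J)$, $\mathcal D'\subset\mathcal D^2$ with the following property. On $\mathcal B=(\mathcal A^1)^2\times\mathcal T'\times\mathcal D'$, the differential $d\Psi_0(\mathbf p_0)$ is surjective with finite-dimensional kernel. Moreover, at $\mathbf p_0$,*
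$$\mathcal P_1\ne0,\qquad\int_{-2}^0\theta e^u\,dt\ne0. \tag{15}$$

*Proof.* **Step 1: the choice of $v$.** Extend both arms of $P$ to infinity. Let $\zeta$ map this domain conformally onto the upper half-plane, sending the two ends to $0,\infty$ and the origin to $1$. By symmetry, $\zeta(Z)=-1$ and the diagonal maps onto the unit semicircle. Consider
$$h=-\tfrac12\log(1+\zeta)+s\log\zeta+L(\zeta), \tag{16}$$
where $s\in\mathbb R$ and $L$ is a real Laurent polynomial.

The function $\operatorname{Im}h$ is locally constant on the $S_j$ away from $Z$, and $1+\zeta$ has a simple zero in $z$. So $u=\operatorname{Re}h$ is the harmonic solution for its boundary values $v$, which are smooth cosine series. We have $\vartheta=(s-\frac14)\pi$. Take $s=\frac12+\gamma/\pi$. Then the first component of $\Pi_0'$ vanishes and has nonzero $s$-derivative, and it does not depend on $L$. Let $h_0$ denote (16) with this $s$ and $L=0$.

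Parametrize the diagonal by $w=(1+i)t$, $0\le t\le1$, and define
$$h^\sharp(t)=-\tfrac13\log t\quad(t<\tfrac12),\qquad h^\sharp(t)=h^\sharp(1-t)+i\pi\quad(t>\tfrac12).$$
The corresponding path $(X,G)$ retraces itself, so its four integrals $\mathcal P$ vanish. By Lemma 1 at $t_0=0$, the derivative (9) maps the continuous functions vanishing at the endpoints onto $\mathbb C^4$.

By Fejér's theorem, real Laurent polynomials are uniformly dense among the continuous functions on the semicircle that are real at its endpoints. So there are real Laurent polynomials $\ell_1,\dots,\ell_8$ such that the map sending $(s_j)\in\mathbb R^8$ to the integrals $\mathcal P$ of $h^\sharp+\sum s_j\ell_j(\zeta)$ is a local diffeomorphism at $0$.

There are also real Laurent polynomials $L_k$ with $e^{\pm(h_0+L_k(\zeta))}\to e^{\pm h^\sharp}$ in $L^1$. To get them, multiply $h^\sharp-h_0$ by cutoffs with values in $[0,1]$ that vanish near $0,\frac12,1$, and approximate the products uniformly. Dominated convergence applies to the cutoff step, with majorant $|e^{\pm h_0}|+|e^{\pm h^\sharp}|$.

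Replace $h^\sharp$ by $h_0+L_k(\zeta)$. The resulting maps $\mathbb R^8\to\mathbb C^4$ converge locally in $C^1$ to the one above. So for large $k$ they take a value $(\eta e^{i\gamma},0,0,0)$, with $\eta>0$ small, at a point where the differential is invertible. For the corresponding $v$ we have $\Pi_0'=0$ and $\mathcal P_1\neq0$, and $\Pi_0'$ is a submersion within the family (16).

**Step 2: the choice of $\theta$.** Put
$$C_1=\int_0^2\theta u_{tt}\,dt,\qquad C_2=-\int_{-2}^0\theta u_{tt}\,dt,\qquad C_3=\int_{-2}^0\theta e^u\,dt.$$
We claim that the seven functionals $(\Pi_0'',C_1,C_2,C_3)$ of $\theta$ are linearly independent on $C_c^\infty(J)$.

A relation between them gives a relation between their densities on $J$. By analyticity, it holds on $(0,2)$ and on $(-2,0)$. As $t\to0$ we have $u_{tt}\sim1/(3t^2)$, which is more singular than all the other densities. On $(0,2)$, this fact and Lemma 1 show that the coefficients of $C_1$ and $\Pi_0''$ vanish. On $(-2,0)$ the remaining two coefficients then vanish. This proves the claim.

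We may therefore choose $\theta\in\mathcal T$ with $\Pi_0''=0$, $C_1=C_2=0$ and $C_3=1$. Moreover, $(\Pi_0',\Pi_0'',C_1,C_2)$ is a submersion in $(v,\theta)$, with $v$ varying in the family (16).

**Step 3: the choice of $\alpha$.** Integrating $a_y=bu_y$ along $x=1$ gives
$$E_1(1)+\alpha_1(1)=u_t(2)-\int_1^2\theta'u_t\,dt=C_1.$$
In the same way, $E_2(1)+\alpha_2(1)=C_2$.

Let $r_1,r_2$ be smooth cosine series, and let $v$ come from (16). There is a unique $\alpha$ with $E_j=r_j$. It is found by applying Lemma 4 with the data $a=u_y-r_1$ on $T_1$ and $b=u_x-r_2$ on $T_2$, keeping the data on $S_3$. By even reflection the $\alpha_j$ are smooth cosine series, and
$$\alpha_j(1)=C_j-r_j(1). \tag{17}$$
Taking $r_j=0$ gives a zero $\mathbf p_*$ of $\Psi_0$ with $\alpha\in\overline{\mathcal D}^{\,2}$.

**Step 4: surjectivity.** Fix smooth cosine series $r_1,r_2$ and $q\in\mathbb R^9$. By Step 2 there is a variation $(\dot v,\dot\theta)$ along which $(\Pi_0',\Pi_0'',C_1,C_2)$ has derivative $(q,r_1(1),r_2(1))$. Apply Step 3 to $(v+s\dot v,\theta+s\dot\theta)$ and $sr_j$, and differentiate at $s=0$. By (17) we get $\dot\alpha\in\overline{\mathcal D}^{\,2}$, and
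$$d\Psi_0(\dot v,\dot\theta,\dot\alpha)=(r_1,r_2,q).$$
So $d\Psi_0(\mathbf p_*)$ has dense range on $(\mathcal A^1)^2\times C_c^\infty(J)\times\mathcal D^2$.

By Lemmas 3 and 4 and (∗), $\partial_v\Psi_0$ is a compact perturbation of $\dot v\mapsto(D\dot v_1,D\dot v_2,0)$. It is therefore Fredholm. The range of $d\Psi_0(\mathbf p_*)$ thus contains a closed subspace of finite codimension. Being dense, it is the whole space, and finite-dimensional spaces $\mathcal T',\mathcal D'$ suffice.

Finally, replace the component $\alpha$ of $\mathbf p_*$ by a $C^1$-close element of $\mathcal D^2$. The implicit function theorem restores $\Psi_0=0$ by a small correction in $\mathcal B$. Surjectivity, the Fredholm property and (15) persist. ∎

## 6. The fold

We next solve (1) on a thin strip $[0,1]\times[0,\delta]$, across which the surface turns through the angle $\pi/2-\varepsilon$. For a sine or cosine series in $x$ with continuous coefficients $\varphi_k(y)$, put $\|\varphi\|=\sum_k\sup|\varphi_k|$. This norm is submultiplicative.

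**Lemma 6.** *Fix $0<\varepsilon<\pi/2$ and a bounded ball of data $(v,a^0)\in\mathcal A^1\times\mathcal A$. Let $\kappa\in C_c^\infty(0,\delta)$ be nonnegative, with $\int\kappa=\pi/2-\varepsilon$. For small $\delta$ there is a weak solution of (1) on the strip, even about $x=0$ and $x=1$, with*
$$u(\cdot,0)=v,\qquad a(\cdot,0)=a^0,\qquad b(1,y)=\kappa(y),\qquad u_y(\cdot,\delta)=0.$$
*It has $u\in C^1$ and $a,b\in C^0$, and it is holomorphic in $(v,a^0)$. Moreover $\|u-v\|=O(\delta)$ and*
$$u_y(\cdot,0)=-\mathsf M_\delta Dv+\mathsf L_\delta a^0+O(\delta)\quad\text{in }\mathcal A. \tag{18}$$
*Here $\mathsf M_\delta,\mathsf L_\delta$ are multipliers with values in $[0,1/\sin\varepsilon]$, independent of the data. For each frequency they tend to $0$ and $\cot\varepsilon$, respectively, as $\delta\to0$. The implied constants depend only on $\varepsilon$ and the ball.*

*Proof.* Put $p=u_y$ and $b=\kappa+\beta$, where $\beta=\int_1^xau_x\,dx$. Then $\beta$ is a cosine series and $\|\beta\|\le\|a\|\|Du\|$. At frequency $\omega=\pi k$ the equations become
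$$u'=p,\qquad p'=\omega^2u-\kappa a+g_1,\qquad a'=\kappa p+g_2,\qquad p(\delta)=0, \tag{19}$$
where $g_1,g_2$ are the coefficients of $-\beta a$ and $\beta p$.

First regard $g_1,g_2$ as given, and put $\mathcal G=\int_0^\delta(|g_1|+|g_2|)$. We claim that
$$\sup(|\omega u|+|p|+|a|)\le C_\varepsilon(|\omega u(0)|+|a(0)|+\mathcal G), \tag{20}$$
with $C_\varepsilon$ independent of $\omega$, $\delta$ and $\kappa$.

Solve the adjoint system
$$\xi'=\kappa\mu-\omega\eta,\qquad\mu'=-\kappa\xi,\qquad\eta'=-\omega\xi,\qquad(\xi,\mu,\eta)(\delta)=(1,0,0).$$
Write $\xi+i\mu=re^{i\psi}$ with $\psi(\delta)=0$. Then
$$r^2=1+\eta^2,\qquad\psi'=-\kappa+\omega\eta\mu/r^2.$$
On the maximal interval ending at $\delta$ where $\xi>0$, the functions $\mu,\eta,r$ are nonnegative and nonincreasing. There $0\le\psi\le\int_y^\delta\kappa\le\pi/2-\varepsilon$, so $\xi\ge r\sin\varepsilon\ge\sin\varepsilon$. The interval is therefore all of $[0,\delta]$.

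By (19),
$$(\xi p+\eta\omega u-\mu a)'=\xi g_1-\mu g_2.$$
The bracket vanishes at $\delta$, and $r$ is nonincreasing. Hence
$$p=-\mathsf M\,\omega u+\mathsf La+\mathcal E,\qquad\mathsf M=\eta/\xi,\quad\mathsf L=\mu/\xi,\quad|\mathcal E|\le\mathcal G/\sin\varepsilon, \tag{21}$$
with $0\le\mathsf M,\mathsf L\le1/\sin\varepsilon$.

We have $\eta\ge\omega(\delta-y)\sin\varepsilon$. So $\mathsf M\ge\eta/r\ge c_\varepsilon:=\frac12\sin\varepsilon$ whenever $\omega(\delta-y)\ge1$. It follows that
$$\int_s^y\omega\mathsf M\ge c_\varepsilon\big(\omega(y-s)-1\big)\qquad(s\le y).$$
Integrating $(\omega u)'=\omega p$ with the help of (21) therefore gives
$$|\omega u(y)|+|p(y)|\le C_\varepsilon\Big(|\omega u(0)|+\mathcal G+\sup_{[0,y]}|a|\Big).$$
Gronwall's inequality for $a'=\kappa p+g_2$, together with $\int\kappa<\pi/2$, proves (20).

Estimate (20) gives uniqueness, and hence existence, for the linear boundary value problem (19) with $u(0),a(0)$ prescribed. Sum it over the frequencies, using $\|u-v\|\le\delta\|p\|$. The nonlinear terms contribute at most $C_\varepsilon\delta(\|\beta a\|+\|\beta p\|)$, and they are cubic in the unknowns. For small $\delta$ we thus have a contraction on a fixed ball for the norm $\|u\|+\|Du\|+\|p\|+\|a\|$. This gives the solution and its holomorphic dependence. Formula (21) at $y=0$ gives (18).

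For fixed $\omega$ we have $\eta\le\sinh(\omega\delta)\to0$, and so $\psi(0)\to\pi/2-\varepsilon$. This gives the limits of the multipliers. ∎

## 7. Gluing

Take $\mathbf p_0$ and $\mathcal B$ from Proposition 5. Since $\mathcal D'$ is finite-dimensional, one value of $\rho$ serves for all parameters in $\mathbf p_0+\mathcal B$. Let $\mathbf p$ range over a ball about $\mathbf p_0$ in the complexification of this space.

Start from the solution $(u,\varepsilon a,\varepsilon b)$ on $P$ given by (14). For each $\varepsilon,\delta$ fix a function $\kappa$ as in Lemma 6. Attach to $T_1$ the fold with data $(v_1,\varepsilon a|_{T_1})$. Attach to $T_2$ the fold with data $(v_2,\varepsilon b|_{T_2})$, interchanging $(x,a)$ and $(y,b)$.

The resulting three functions are continuous on $P_\delta\setminus\{Z\}$. For the third function across $T_1$, this follows from $b_x=au_x$ and $\theta'(2)=\kappa(0)=0$. The edge $T_2$ is treated in the same way. Condition 3 of admissibility holds with
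$$\Theta=\varepsilon\theta\quad(|t|\le2),\qquad\Theta'=\kappa(|t|-2)\quad(|t|\ge2).$$
Note that $\Theta(\pm(2+\delta))=\pm\pi/2$.

Let $\mathcal J_j\in\mathcal A$ be the normal derivative of $u$ on $T_j$ computed from $P$, minus the same derivative computed from the fold. Define
$$\Psi_{\varepsilon,\delta}=\big((1+\mathsf M_\delta)^{-1}\mathcal J_1,\ (1+\mathsf M_\delta)^{-1}\mathcal J_2,\ \Pi',\ \varepsilon^{-1}\Pi''\big).$$

The periods make sense even when $\mathcal J_j\neq0$. We compute $\Pi'$ by integrating (2) and (3) along the diagonal, and use (10) and (11) to impose (12). The singular term $-\frac13\log|w-Z|$ contributes nothing to $\varpi$ on the diagonal, and all coefficients are integrable. In $\Pi''$ we interpret the imaginary part as $1/(2i)$ times the difference of the values at $\Theta$ and $-\Theta$. With these conventions $\Psi_{\varepsilon,\delta}$ is holomorphic.

**Lemma 7.** $\displaystyle\lim_{\varepsilon\to0}\limsup_{\delta\to0}\ \sup_{\mathbf p}\|\Psi_{\varepsilon,\delta}(\mathbf p)-\Psi_0(\mathbf p)\|=0.$

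*Proof.* On $T_1$ the derivative from $P$ is $u_y=Dv_1+K_1$. By (18),
$$(1+\mathsf M_\delta)^{-1}\mathcal J_1=u_y-(1+\mathsf M_\delta)^{-1}(\mathsf M_\delta K_1+\varepsilon\mathsf L_\delta a)+O(\delta).$$
Both $K_1$ and $a|_{T_1}$ are bounded in $C^1$. By (∗), the right side tends uniformly in $\mathcal A$ to $u_y-\varepsilon\cot\varepsilon\,a$ as $\delta\to0$. This tends to $E_1$ as $\varepsilon\to0$. The second component is the same.

The folds contribute $O(\delta)$ to the integrals along $S_3$. On $P$, the triple $(u,\varepsilon a,\varepsilon b)$ tends to the planar solution. By (10), the vertical constant in $f$ tends to zero. Hence $\Pi'\to\Pi_0'$. Finally, (9) gives $\varepsilon^{-1}\Pi''\to\Pi_0''$. ∎

Choose $\delta=\delta(\varepsilon)\le\varepsilon^2$ so small that $\Psi_{\varepsilon,\delta}\to\Psi_0$ uniformly and $|u-v_j|\le\varepsilon$ in the folds. By Cauchy's estimates, the derivatives converge uniformly on a smaller ball.

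On a closed real complement of its kernel, $d\Psi_0(\mathbf p_0)$ is an isomorphism. For small $\varepsilon$, the map
$$\mathbf q\mapsto\mathbf q-d\Psi_0(\mathbf p_0)^{-1}\Psi_{\varepsilon,\delta}(\mathbf p_0+\mathbf q)$$
is a contraction of a small ball in that complement. We obtain real zeros $\mathbf p_\varepsilon$ of $\Psi_{\varepsilon,\delta}$ with $\mathbf p_\varepsilon\to\mathbf p_0$.

**Smoothness.** From now on $(u,a,b)$ denotes the glued solution at $\mathbf p_\varepsilon$, with the factor $\varepsilon$ absorbed. Since $\mathcal J_j=0$, the function $u$ and its even reflections are $C^1$ away from $Z$ and satisfy $\Delta u=-ab$ weakly.

The continuous pair $(a,b)$ solves the first two equations of (1) on $P_\delta$, with the smooth data $\varepsilon\alpha$ and $\Theta'$. These data remain smooth under even reflection. Repeat the two stages of Section 4, on rectangles enlarged by reflection in the edges of $P_\delta$. By uniqueness in Lemma 4, if the reflected $u$ is $C^r$, then so are the reflected $a$ and $b$. Elliptic regularity then gives $u\in C^{r+1}$. By induction, the solution is admissible.

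Proposition 2 now gives a smooth map $\Xi$ on $M$ for which $Y$ is an immersion. We record two further properties.

**(a)** As $\varepsilon\to0$, $\Xi$ converges uniformly on $P$ to the planar solution $\Xi_0$ belonging to $\mathbf p_0$. To see this, integrate (2) and (3) along segments from $0$. On these segments the variation of $\arg(w-Z)$ and the integral of $|w-Z|^{-1/3}$ are uniformly bounded. Across a fold $\Xi$ changes by $O(\delta)$, by (3). So the vertical translations also tend to zero.

**(b)** For small $\varepsilon$, $Y$ takes distinct values at the $4g-4$ copies of $Z$ in $M$. Indeed, the horizontal part of $Y(Z)$ tends to $\mathcal P_1$. Up to sign, its height is
$$\int_{-2-\delta}^0e^u\sin\Theta\,dt=\varepsilon\Big(\int_{-2}^0\theta e^u\,dt+o(1)\Big).$$
Both are nonzero by (15). So the stabilizer of $Y(Z)$ in $\Gamma$ is $\{1,R_\nu\}$.

## 8. Proofs of Theorems A and B

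### Proof of Theorem A

For $c_0\ne0$, formula (4) defines smooth immersions $F_c,F_{c^*}:M\to\mathbb R^3$. By Section 2.1 they have the same metric and mean curvature away from the copies of $Z$, and hence everywhere by continuity. It remains to choose $c$ and $\varepsilon$.

By (a), $F_c(M)$ converges in the Hausdorff metric to a compact set $\Sigma_c$. This set is the union of the finitely many tiles obtained by applying (4) to the maps $R\,\Xi_0$ on $P$, for $R\in\Gamma$.

**Claim.** *For almost every $c\in\mathbb H$, the sets $\Sigma_c$ and $\Sigma_{c^*}$ are not congruent.*

On each limit tile use $w$ or $\bar w$ as coordinate, so that $n=\mathbf k$ and $G=\bar f$ is holomorphic. Write $c=c_0+c_h+c_3\mathbf k$ with $c_h$ horizontal, and put $r=(c_0^2+c_3^2)^{1/2}$. By (7) and (8), the tiles are minimal, with fundamental forms
$$\mathrm I=(r^2+|f+c_h|^2)^2e^{2u}|dw|^2,\qquad\mathrm{II}=2\operatorname{Re}\big((c_3+ic_0)dw^2\big),\qquad\mathrm{III}=\frac{4r^2|df|^2}{(r^2+|f+c_h|^2)^2}.$$
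Thus $\mathrm{III}$ is the pullback by $f$ of the round metric on $\mathbb C\cup\{\infty\}$ associated with the point $(-c_h,r)$ of hyperbolic upper half-space.

Suppose an isometry $A$ maps $\Sigma_c$ onto $\Sigma_{c^*}$. Cover $\Sigma_{c^*}$ by finitely many compact embedded pieces of tiles and apply Baire's theorem. We obtain a diffeomorphism $\Lambda$, from a disc in one tile to an open subset of a tile, with $F_{c^*}\circ\Lambda=A\circ F_c$.

The map $\Lambda$ preserves $\mathrm I$ and $\mathrm{III}$, and it preserves $\mathrm{II}$ up to sign. Since $\mathrm I\cdot\mathrm{III}=4r^2|dw|^4$, it is a Euclidean motion of the coordinate plane. After shrinking the disc,
$$f\circ\Lambda=\Phi\circ f \tag{22}$$
for an isometry $\Phi$ of the round metric.

Only countably many pairs $(\Lambda,\Phi)$, with $\Lambda$ a Euclidean motion and $\Phi$ a Möbius or anti-Möbius map, satisfy (22) on some disc. This statement does not involve $c$. Suppose it fails. Then for some fixed disc and some fixed pair of tiles there are distinct such motions $\Lambda_k$ converging to another such motion $\Lambda$.

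On a smaller disc, the motions $\Lambda^{-1}\Lambda_k$ preserve the Schwarzian differential $\mathcal S\,dw^2$ of $G$. Normalize $\Lambda^{-1}\Lambda_k(w)-w$ and pass to a limit. We get a nonzero complex affine function $q$ with $q\mathcal S'+2q'\mathcal S=0$. So $q^2\mathcal S$ is constant on the tile, which by symmetry we may take to be $P$.

Since $G'=e^{-h}$, we have $\mathcal S\sim-\frac7{18}(w-Z)^{-2}$ at $Z$. This forces $q(Z)=0$, and then $\mathcal S\equiv-\frac7{18}(w-Z)^{-2}$. But $G$, and hence $\mathcal S$, is real on $S_1\subset\mathbb R$, whereas $Z\notin\mathbb R$. This contradiction proves countability.

Each of the countably many pairs can occur only for a null set of $c$.

- If $\Lambda(w)=e^{i\varphi}w+\text{const}$, comparison of $\mathrm{II}$ gives $(c_3-ic_0)e^{2i\varphi}=\pm(c_3+ic_0)$.
- If $\Lambda$ reverses orientation, so does $\Phi$. Its extension to hyperbolic space fixes $(-c_h,r)$, and its fixed set lies in a hyperbolic plane.

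This proves the claim.

Fix $c$ as in the claim, with $c_0\neq0$. Congruence of compact sets is preserved under Hausdorff limits. So $F_c(M)$ and $F_{c^*}(M)$ are not congruent for small $\varepsilon$. Fix such an $\varepsilon$ for which (b) holds. Noncongruence persists under small changes of $c$.

By (4) and (b), the difference of the values of $F_c$ at two copies of $Z$ is a nonzero polynomial in $c$. After a small change of $c$, each of $F_c,F_{c^*}$ therefore separates the copies of $Z$. By (7), every umbilic is a copy of $Z$, and umbilics exist because $\chi(M)\ne0$. An immersion that factors through a nontrivial covering would identify two umbilics. Hence $F_+=F_c$ and $F_-=F_{c^*}$ have all the required properties. ∎

### Proof of Theorem B

Take $c=1$ and $c'>0$ real, and consider the four immersions $F_{\pm c,\pm c'}:M\to\mathbb R^4$. By (5), they are isometric, and matching their frames $(N,N_0)$ gives parallel isometries of normal bundles that preserve $\vec H$.

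The closed surface $Y$ is not minimal, so there is a point where $a+b\ne0$. The quantity $F_{xy}\cdot\vec H$ is invariant under all isometries of $\mathbb R^4$. By (6), its values at that point are a fixed nonzero multiple of $\pm|\lambda'|^2\pm c'|\lambda|^2$. For large $c'$ these four numbers are distinct. So the four immersions are pairwise noncongruent.

By [PV, Section 4], if one component of the Gauss map of a nonminimal surface is harmonic, then $\vec H$ has only isolated zeros. Here $\vec H$ vanishes near $Z$ but not identically. So neither component is harmonic, and [PV, Theorem 1] shows that there are no further mates. ∎

## 9. Proof of Proposition C

We use the rigidity case of the positive mass theorem with corners. It originates with Miao [M] and Shi–Tam [ST]. The following form, with no restriction on the topology of the corner, is contained in Lee–LeFloch [LL].

> Let $\mathcal X$ be a complete connected orientable 3-manifold with one end, which is asymptotically flat. Suppose $\mathcal X$ is obtained by gluing two smooth manifolds of nonnegative scalar curvature along an isometry of their compact boundaries, and that the two mean curvatures agree for a common coorientation. If the mass is zero, then $\mathcal X$ is isometric to $\mathbb R^3$.

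Let $F_\pm$ be embeddings of a closed connected surface with the same metric and mean curvature. Let $\Omega_\pm$ be the domains they bound.

Suppose the normals defining the mean curvature are both outward or both inward. Glue $\overline{\Omega}_+$ to $\mathbb R^3\setminus\Omega_-$ by $F_-\circ F_+^{-1}$. The result is Euclidean outside a compact set, so it has mass zero and is isometric to $\mathbb R^3$. On the two connected pieces this isometry is given by Euclidean isometries $A_\pm$. Then $A_+F_+=A_-F_-$, so the embeddings are congruent.

Suppose instead that one normal is outward and the other inward. Place $\Omega_+$ in a large flat 3-torus $\mathbb T$, and glue $\mathbb T\setminus\Omega_+$ to $\mathbb R^3\setminus\Omega_-$. The mean curvatures again agree and the mass is zero. But this manifold contains a closed geodesic, so it is not $\mathbb R^3$. Hence this case does not occur. ∎
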